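\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[font=small,labelfont=bf]{caption}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
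\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wr}{Wr}

\title{The number of planar ends of a complete minimal surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine for every closed surface $M$ the numbers $n$ such that $M$ with $n$ points removed admits a complete minimal immersion into Euclidean three-space with finite total curvature and embedded planar ends. For the sphere, the answer is known and has Bryant's gaps $2,3,5,7$. We prove that the possible numbers for the projective plane are $n=3$ and $n\ge5$. For all remaining surfaces they are $n\ge3$ if the Euler characteristic is odd and $n\ge4$ if it is even. In particular, every orientable genus occurs with four ends, and none occurs with three. The examples are obtained by opening the end of a Chen--Gackstatter surface into planar ends, with or without a cross-cap, and by inserting catenoidal necks at points of tangency. Their inversions are closed Willmore surfaces of energy $4\pi n$.
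\end{abstract}

\section{Introduction}
Planar ends are the simplest ends of a complete minimal surface in $\R^3$, and classical transformations can create them. Corro, Ferreira and Tenenblat~\cite{CFT} attached embedded planar ends to the catenoid by Ribaucour transformations; see also~\cite{MRT}. Takeshita and Yasumoto~\cite{TY} superposed two such transformations and counted the resulting planar ends, which have multiplicity $1$ or $3$. These surfaces have genus zero and keep two catenoidal ends. The counting problem is much more restrictive when all ends are embedded and planar. For a closed connected surface $M$, let $\E(M)$ be the set of integers $n\ge1$ such that $M$ with $n$ points removed admits a complete minimal immersion into $\R^3$ with finite total curvature and embedded planar ends. Branch points are not allowed.

The set $\E(M)$ also arises in conformal geometry. Bryant~\cite{Br84} showed that inverting such a surface gives a closed Willmore surface of energy $4\pi n$, and that all Willmore spheres are obtained in this way. He proved that $2,3,5,7\notin\E(S^2)$~\cite{Br88}. All other numbers occur; see~\cite{Br84,Ku87} for even $n$ and~\cite{PX,He} for odd $n\ge9$. Kusner~\cite{Ku87} constructed projective planes for all odd $n\ge3$, and Costa~\cite{Co} constructed tori with four ends. Further tori were studied in~\cite{Sh,BT}. Kusner and Schmitt~\cite{KS} found a Klein bottle with four ends and excluded tori with three. They expected three ends to be impossible in every orientable genus, and they left the construction of higher genus examples open because of the period problem and the possibility of branch points. To our knowledge, $\E(M)$ has been determined only for the sphere.

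Here we determine $\E(M)$ for all other closed surfaces (Theorem~\ref{main}). Table~\ref{tab} gives the result. The least number of ends does not grow with the genus, and Bryant's gaps at $5$ and $7$ disappear already for the torus. Exactly one further gap appears: the projective plane admits three ends and every number from five on, but not four. When the Euler characteristic is odd, the inverted three-ended surfaces are minimizers of the Willmore energy (Corollary~\ref{willmore}).

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ll}
\hline
Closed surface $M$ & Elements $n$ of $\E(M)$\\
\hline
sphere (previously known) & $n\ne2,3,5,7$\\
orientable, of positive genus & $n\ge4$\\
projective plane & $n=3$ and $n\ge5$\\
nonorientable, $\chi(M)$ odd and negative & $n\ge3$\\
nonorientable, $\chi(M)$ even & $n\ge4$\\
\hline
\end{tabular}
\caption{The possible numbers of ends when all ends are embedded and planar (Theorem~\ref{main}).}
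\label{tab}
\end{table}

There are two constructions. The first starts from the surfaces of genus $\gamma$ with one Enneper end, due to Chen and Gackstatter~\cite{CG}, Sato~\cite{Sa}, and Weber and Wolf~\cite{WW}. We show that their period map has odd degree on the full deformation space, with no symmetry imposed (Proposition~\ref{stable}). The period problem therefore remains solvable after any small modification. We then replace the Enneper end by a sphere with planar ends that lies far along its L\'opez--Ros deformation~\cite{LR}. In this limit, one planar end of multiplicity $1$ or $3$ can be exchanged for a cross-cap (Proposition~\ref{crosscap}). The second construction inserts any number of catenoidal necks at a point where two sheets touch (Proposition~\ref{necks}). It uses Traizet's technique of opening nodes~\cite{Tr}; connected sums along one neck were constructed by Yang~\cite{Ya}. The necks are placed at the zeros of a Hermite polynomial, a configuration used for helicoids by Traizet and Weber~\cite{TW}.

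The sections are arranged as follows. Section~\ref{sec:prelim} collects what we need from the spinor representation. Section~\ref{sec:obstructions} proves the nonexistence statements. Sections~\ref{sec:enneper} and~\ref{sec:necks} contain the two constructions. Section~\ref{sec:examples} supplies their initial data and completes the classification.

\section{Preliminaries}\label{sec:prelim}
In this section, we express the planar end condition in terms of spinors, following~\cite{KS}, and prove two transversality lemmas in genus zero. A dot denotes the complex bilinear extension of the Euclidean inner product.

\subsection{The spinor representation}
Let $\Sigma$ be a compact Riemann surface and $S$ a line bundle whose square is the canonical bundle. Meromorphic sections of $S$ are called \emph{spinors} and are written locally as $u(x)\sqrt{dx}$. Every complete orientable minimal surface of finite total curvature is given by two spinors without common zeros through
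\begin{equation}\label{weier}
f=\Re\int\Phi,\qquad
\Phi=\tfrac12\bigl(s_1^2-s_2^2,\ \ii(s_1^2+s_2^2),\ 2s_1s_2\bigr).
\end{equation}
Conversely, such a pair gives a complete minimal immersion of finite total curvature whenever $\Re\Phi$ is exact off the poles. With $g=s_2/s_1$, the unit normal is
\[
\nu=\frac{(2\Re g,\,2\Im g,\,|g|^2-1)}{1+|g|^2}.
\]
An end is embedded and planar exactly when $\Phi$ has a double pole without residue. Equivalently, $s_a=(r^a/x+O(x))\sqrt{dx}$ with $(r^1,r^2)\ne(0,0)$. Thus both spinors have at most a simple pole and no constant term, a condition independent of the coordinate.

If $\Phi=(vx^{-2}+cx^{-1}+\cdots)\,dx$ with $v\ne0$, then $\Phi\cdot\Phi=0$ gives $v\cdot c=0$. Hence a real or purely imaginary residue at a double pole is a multiple of the limiting normal. We use this observation several times.

A nonorientable surface is described on its orientation cover. The deck transformation is an antiholomorphic involution $I$ without fixed points, and $f\circ I=f$, so that $I^*\Phi=\overline\Phi$.

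\subsection{Spheres with embedded planar ends}
On $\CP$ we identify $u(z)\sqrt{dz}$ with the rational function $u$. The spinor has order $k$ at $\infty$ if $u$ behaves like $z^{-k-1}$. For a finite set $Z\subset\CP$, let $\K(Z)$ be the space of spinors that are holomorphic off $Z$ and have at most a simple pole and no constant term at each point of $Z$. If $Z=\{z_1,\dots,z_n\}\subset\C$, we denote the constant term at $z_j$ by $c_j$. Thus
\begin{equation}\label{cj}
\psi=\sum_j\frac{r_j}{z-z_j}\quad\text{has}\quad c_j(\psi)=\sum_{i\ne j}\frac{r_i}{z_j-z_i},
\end{equation}
and $\K(Z)$ is the kernel of a skew-symmetric matrix. We write $\Wr(\psi,\xi)=\psi\xi'-\xi\psi'$.

\begin{lemma}\label{indep}
Let $Z\subset\C^*$, and let $\psi\in\K(Z)$ have $r_n\ne0$. Suppose that $\psi$ vanishes to order at least $m$ at $0$ and at least $m'$ at $\infty$.
\begin{enumerate}
\item[(a)] Consider $c_1,\dots,c_{n-1}$, the first $m$ Taylor coefficients at $0$, and the coefficients of $z^{-1},\dots,z^{-m'}$ at $\infty$ as functions of $(z_j,r_j)$. Their differentials at $\psi$ are independent.
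\item[(b)] Suppose that the only elements of $\K(Z)$ vanishing to order $m$ at $0$ are the multiples of $\psi$. On the space of spinors with poles of order at most $1$ on $Z$ and at most $m$ at $0$, the linear forms $c_1,\dots,c_{n-1}$ are independent, and $c_n$ vanishes on their common kernel.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\dot\psi$ be the variation of $\psi$ caused by $(\dot z_j,\dot r_j)$. A linear relation among the differentials can be written as
\[
\sum_j\rho_j\dot c_j+\Res_0(\xi\dot\psi\,dz)+\Res_\infty(\xi\dot\psi\,dz)=0,\qquad
\xi=\sum_j\frac{\rho_j}{z-z_j}+\sum_{l=-m}^{m'-1}\lambda_lz^l,
\]
with $\rho_n=0$. Let $\psi_j^1,\xi_j^1$ be the coefficients of $z-z_j$ in the Laurent series of $\psi,\xi$. Then
\[
\Res_{z_j}(\xi\dot\psi\,dz)=\rho_j\dot c_j+c_j(\xi)\dot r_j+(r_j\xi_j^1-\rho_j\psi_j^1)\dot z_j .
\]
The residue theorem therefore gives $c_j(\xi)=0$ and $r_j\xi_j^1=\rho_j\psi_j^1$ for every $j$. These identities show that $\Wr(\psi,\xi)$ has no pole on $Z$. It is $O(z^{-1})$ at $0$ and $O(z^{-3})$ at $\infty$, so it vanishes. Hence $\xi$ is a multiple of $\psi$, and $\rho_n=0$ forces $\xi=0$.

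(b) For a relation $\sum\rho_jc_j=0$ with $\rho_n=0$, put $\xi=\sum\rho_j/(z-z_j)$. Apply the residue theorem to $\xi\eta\,dz$, where $\eta$ runs through the given space. It shows that $\xi\in\K(Z)$ and that $\xi$ vanishes to order $m$ at $0$. Thus $\xi=0$ as before. The residue theorem for $\psi\eta\,dz$ gives $\sum r_jc_j(\eta)=0$, which proves the last assertion.
\end{proof}

\begin{definition}
A nonflat minimal sphere with embedded planar ends at $Z$ is \emph{nondegenerate} if $\dim\K(Z)=2$. A projective plane is nondegenerate if its orientation cover is.
\end{definition}

\begin{lemma}\label{rank}
Let $\psi_1,\psi_2$ be a basis of $\K(Z)$, where $Z\subset\C$. As a function of the poles and residues, the map $(c_j(\psi_1),c_j(\psi_2))_j\in\C^{2n}$ has rank at least $2n-3$ at this point. Moreover, the Pfaffian of the matrix in~\eqref{cj} has nonzero differential at $Z$.
\end{lemma}
\begin{proof}
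As in Lemma~\ref{indep}(a), a relation among the differentials is a pair $\xi_1,\xi_2\in\K(Z)$ with $\Wr(\psi_1,\xi_1)+\Wr(\psi_2,\xi_2)=0$. The pair $(\psi_2,0)$ is not a relation, so the relations form a space of dimension at most $3$. At a skew-symmetric matrix of corank $2$, the differential of the Pfaffian is a nonzero multiple of the variation of the matrix evaluated on a basis of the kernel. This is the combination of differentials belonging to $(\psi_2,0)$, and hence it is nonzero.
\end{proof}

The following spheres are the starting point of both constructions.

\begin{example}[cf.~\cite{Br84}]\label{bryant}
Let $p=2e+1\ge3$, and let $Z_p$ be the set of $p$th roots of unity. The constant term of $z^l/(z^p-1)$ at $\omega\in Z_p$ is $(l-e)\omega^l/p$. Hence
\begin{equation}\label{basic}
\psi_*=\frac{z^e}{z^p-1},\qquad
\eta_{(m)}=\frac{(e+m)z^p+e+1-m}{z^m(z^p-1)}\quad(m=0,1,2)
\end{equation}
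have no constant terms on $Z_p$, and $\K(Z_p)=\C\psi_*$. It follows that $\psi_*,\eta_{(0)}$ form a basis of $\K(Z_p\cup\{\infty\})$. They have no common zero. Thus there is a nondegenerate sphere with $n$ ends for every even $n\ge4$.
\end{example}

\section{Obstructions for small numbers of ends}\label{sec:obstructions}
In this section, we exclude the numbers missing from the last four rows of Table~\ref{tab}. A complete flat minimal immersion is a plane, so we consider only nonflat surfaces.

\subsection{At most three ends}
We first show that the limiting normals cannot be coplanar; compare~\cite{HKM}.

\begin{lemma}\label{span}
If all ends of a nonflat complete minimal surface of finite total curvature are embedded and planar, then their limiting normals span $\R^3$.
\end{lemma}
\begin{proof}
Suppose that all limiting normals are horizontal. The vector field $Y=(x_1,x_2,-x_3)$ has tangential divergence $2\nu_3^2$. Each end is a graph over a vertical plane, with bounded height and gradient $O(r^{-2})$. Cut it along the circle $r=R$ in polar coordinates $(r,\vartheta)$ on this plane. The flux of $Y$ through the cut is
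\[
\int_0^{2\pi}R^2\cos2\vartheta\,d\vartheta+O(R^{-1})=O(R^{-1}).
\]
Since the surface is minimal, the divergence theorem gives $\int\nu_3^2\,dA=0$. The Gauss map is then locally constant, which is a contradiction.
\end{proof}

This lemma provides the general position needed to count triple points. For such topological arguments in this setting, see~\cite{Ku87,KS}.

\begin{proposition}\label{three}
Let $M\ne S^2$ and $n\in\E(M)$. Then $n\ge3$, and $n=3$ implies that $\chi(M)$ is odd.
\end{proposition}
\begin{proof}
Lemma~\ref{span} gives $n\ge3$. Let $n=3$. By the monotonicity formula, no point of $\R^3$ has three preimages, since otherwise the surface would be a cone. An inversion centered off the surface therefore gives an immersion of $M$ with exactly one triple point. By Lemma~\ref{span}, the three sheets there have independent normals. Immersions close to this one in $C^1$ are uniformly locally injective, so by compactness they also have exactly one triple point. By Banchoff's theorem~\cite{Ba}, the number of triple points of a generic immersion is congruent to $\chi(M)$ modulo $2$.
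\end{proof}

\subsection{Projective planes with four ends}
The next proof uses Bryant's observation~\cite{Br88} that the complex conformal group acts on meromorphic null curves. We use this action to put the curve in a normal form and then compute the signature of its real structure.

\begin{proposition}\label{four}
We have $4\notin\E(\RP)$.
\end{proposition}
\begin{proof}
Suppose that such a surface exists, and let $s=(s_1,s_2)^T$ be its spinors on $\CP$. The symmetric matrix $F=\int ss^T$ is rational with eight simple poles, and $\det F$ has at most simple poles. Let $D$ be a section of $\mathcal O(8)$ vanishing at the ends, and put
\begin{equation}\label{five}
A=DF_{11},\quad B=DF_{12},\quad C=DF_{22},\quad E=D\det F,\qquad W=D\Wr(s_1,s_2).
\end{equation}
Let $V$ be the span of $D,A,B,C,E$ in $H^0(\mathcal O(8))$. At every point, $V$ contains sections of vanishing orders $0$ and $1$. The generators satisfy
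\begin{equation}\label{quadric}
AC-B^2-DE=0 .
\end{equation}
Furthermore, $W$ is a nonzero section of $\mathcal O(4)$ whose divisor is invariant under $I$.

We may add a constant symmetric matrix to $F$, change the basis $s_1,s_2$, or replace $(F,s,D)$ by $(F^{-1},\ii F^{-1}s,D\det F)$. These operations preserve $V$. They preserve $W$ and the quadratic form in~\eqref{quadric} up to constant factors. We call the triples obtained in this way \emph{charts}.

\emph{Normal form.} Choose a zero of $W$, of order $k-1$. Its image under $I$ is a zero of the same order, so $k\in\{2,3\}$. Take a chart in which $D$ does not vanish at the chosen point. Then $s$ is finite and nonzero there. In a local coordinate $x$, we can arrange that $s_1,s_2$ have orders $0,k$ and that $F(0)=0$. Then $\det F$ has order $2k+2$, and the components of $F^{-1}s$ have orders $-1$ and $-k-1$. Pass to the inverted chart, and use a coordinate $w$ that is $\infty$ at the chosen zero and $0$ at its image under $I$. After rescaling the spinors,
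\[
\deg D=6-2k,\qquad s_1\sim1,\quad s_2\sim w^k\quad(w\to\infty),\qquad I(w)=-\varrho/\overline w\quad(\varrho>0).
\]
We claim that $D(0)\ne0$ and $s_1(0)\ne0$, and that, after subtracting a multiple of $s_1$ from $s_2$,
\begin{equation}\label{sign}
s_2/s_1\sim\lambda w^k\quad(w\to0),\qquad(-1)^k\lambda<0 .
\end{equation}
If $k=3$, then $D$ is constant, $s_1=1$ and $s_2'=3w^2$, so the claim holds with $\lambda=1$.

Let $k=2$. At a double root of $D$, the matrix $F$ would have a pole of order at most $2$. Then $s$, $F$ and $\det F$ would have at most simple poles, and all of $V$ would vanish there. Hence the roots are distinct, and after rescaling we have $D=z^2-1$ with $z=w+b$. The points $z=\pm1$ are embedded planar ends of the chart. Since $\K(\{\pm1\})=0$, the spinors are determined by their polynomial parts. Up to adding a multiple of $s_1$ to $s_2$,
\[
s_1=\frac{z^2+3}{z^2-1},\qquad s_2=z^2-1+\mu\frac{z(z^2-5)}{z^2-1},\qquad
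W=2z^3+\mu z^2+14z+15\mu
\]
for some $\mu\in\C$. Put $\beta=b^2$. Since $W$ vanishes at $z=b$, we have $\mu(\beta+15)=-2b(\beta+7)$. Thus $\beta\ne-15$ and
\[
W=\frac{2w}{\beta+15}\Bigl((\beta+15)w^2+2b(\beta+19)w+(\beta+3)(\beta+35)\Bigr).
\]
The roots $w_1,w_2$ of the last factor are nonzero and interchanged by $I$. Hence $w_1/w_2<0$, so $(w_1+w_2)^2/(w_1w_2)\le0$. This means that
\[
\beta(\beta+19)^2+\tau(\beta+3)(\beta+15)(\beta+35)=0\qquad\text{for some }\tau\ge0 .
\]
For $\tau>0$, this cubic changes sign on each of $(-35,-19)$, $(-19,-15)$ and $(-3,0)$. Thus in all cases $\beta$ is real and lies in $(-35,-15)\cup(-3,0]$. Since $(s_2/s_1)'=WD/(z^2+3)^2$, the claim follows with
\[
\lambda=\frac{(\beta-1)(\beta+35)}{(\beta+3)(\beta+15)}<0 .
\]

\emph{The real structure.} On polynomials of degree at most $8$, define the antilinear involution $P^*(w)=\varrho^{-4}w^8\overline{P(I(w))}$. For the original surface, we can normalize $Y=\int\Phi$ by $Y\circ I=\overline Y$, and its denominator by $D^*=D$. Since $\det F=-Y\cdot Y$, the space $V$ is invariant under $*$, and the form in~\eqref{quadric} is a multiple of a real form of signature $(4,1)$ in generators fixed by $*$.

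Return to the normal form and arrange that $F=0$ at $w=0$. Then $D,A,B,C,E$ have
\[
\text{orders}\quad 0,\ 1,\ k+1,\ 2k+1,\ 2k+2\qquad\text{and degrees}\quad 6-2k,\ 7-2k,\ 7-k,\ 7,\ 8 .
\]
Both lists are strictly increasing. Comparing orders and degrees, we see that $D^*,A^*,B^*$ are multiples of $E,C,B$, respectively. After multiplication by a constant, the form in~\eqref{quadric} becomes $\kappa AA^*-BB^*+\kappa'DD^*$. Here $BB^*$ is a square of a real generator, while $AA^*$ and $DD^*$ are sums of two squares. The signature therefore forces $\kappa,\kappa'>0$. With $h=B/A$, we obtain
\[
\kappa=\frac{AC}{B^2}\,h(w)\overline{h(I(w))}.
\]
Now $(k+1)h\sim\lambda w^k$ at $0$ and $(k+1)h\sim w^k$ at $\infty$, while $AC/B^2\to(k+1)^2/(2k+1)$ at $0$. Letting $w\to0$ gives $\kappa=\lambda(-\varrho)^k/(2k+1)$, contradicting~\eqref{sign}.
\end{proof}

\section{Opening an Enneper end into planar ends}\label{sec:enneper}
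In this section, we prove that the period problem for surfaces with one Enneper end is stable under perturbation. We then modify these surfaces in a small neighborhood of the end.

\subsection{The degree of the period map}
Fix $\gamma\ge1$. We begin with the symmetric period problem studied in~\cite{Sa,WW}. Let $\mathcal Z$ be the $2\gamma$-dimensional convex set of real configurations
\[
a_0<b_1<a_1<\dots<b_\gamma<a_\gamma,\qquad\textstyle\sum a_i=0 .
\]
Put $P=\prod(z-a_i)$, $T=\prod(z-b_i)$ and $R=P/T$. Because the zeros and poles interlace,
\begin{equation}\label{partial}
R=z-c-\sum_i\frac{\mu(b_i)}{z-b_i},\qquad
\frac1R=\sum_i\frac{\mu(a_i)}{z-a_i},\qquad\sum_i\mu(a_i)=1,
\end{equation}
with positive \emph{weights} $\mu$. We call the $2\gamma$ intervals between consecutive points \emph{edges}. For $1/2\le\theta<1$, let $\Psi_\theta:\mathcal Z\to\R^{2\gamma}$ have the components
\[
(1-\theta)\int_E\bigl(|R|^\theta-|R|^{-\theta}\bigr)\,dz ,
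\]
where $E$ runs through the edges. This family extends continuously to $\theta=1$, with component $\mu(b)-\mu(a)$ for the edge joining a zero $a$ to a pole $b$. The limit $\theta\to1$ corresponds to letting the order of dihedral symmetry tend to infinity; compare~\cite{Yol}.

\begin{lemma}\label{degree}
The zero set of $\Psi_{1/2}$ is compact, and $\Psi_{1/2}$ has degree $\pm1$ on a neighborhood of it.
\end{lemma}
\begin{proof}
At a zero of $\Psi_1$, all weights equal $\mu=1/(\gamma+1)$. By~\eqref{partial}, this is equivalent to
\[
T=\mu P',\qquad P-\mu zP'+\mu^2P''=0 .
\]
The second equation has no nonzero polynomial solution of degree at most $\gamma$. Its monic solution is a rescaled Hermite polynomial, so $\Psi_1$ has exactly one zero. Along a vector in $\ker d\Psi_1$ all weights are stationary, so $\dot P,\dot T$ satisfy the same linear equations and vanish. Thus the zero is nondegenerate. It remains to show that the zeros of $\Psi_\theta$ for $1/2\le\theta<1$ stay in a compact subset of $\mathcal Z$.

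Consider such a zero and an edge $E$ of length $\ell$, with endpoints $a,b$. Write $|R|=H\,|z-a|/|z-b|$ on $E$. The points on either side of $E$ contribute an alternating sum of decreasing terms to $(\log H)'$. It follows that $H$ decreases strictly from $a$ towards $b$. Since the component of $\Psi_\theta$ vanishes, and would also vanish for $H\equiv1$, we have $H(a)>1>H(b)$. Equivalently,
\begin{equation}\label{weights}
\mu(a)<\ell,\qquad\mu(b)<\ell .
\end{equation}
Evaluating~\eqref{partial} at the zeros of $R$ now gives $|a_i-c|\le\gamma$, so the configurations are bounded. It also gives, on $E$,
\begin{equation}\label{bounds}
\Bigl||R|-\frac{\mu(b)}{|z-b|}\Bigr|\le2\gamma,\qquad
\Bigl|\frac1{|R|}-\frac{\mu(a)}{|z-a|}\Bigr|\le\gamma .
\end{equation}
By~\eqref{weights}, it suffices to bound the weights from below.

Take a sequence of zeros along which $\theta$, the points and the weights converge. Integrating~\eqref{bounds} gives $|\mu(a)^\theta-\mu(b)^\theta|\le6\gamma^2(1-\theta)$. If $\theta\to1$, all weights therefore tend to $1/(\gamma+1)$.

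Suppose that $\lim\theta<1$ and that some weight tends to $0$. Since $\sum\mu(a_i)=1$, there is an edge $E$ on which exactly one of the two weights tends to $0$. Say that $\mu(b)\to0$; the other case is the same with $1/R$ in place of $R$. Let $R_*$ and $b_*$ be the limits of $R$ and $b$. By~\eqref{weights}, all points tending to $b_*$ have weights tending to $0$. Thus $R_*$ has neither a zero nor a pole at $b_*$. Listed in the direction away from $E$, these points are therefore $b=b^1,a^1,\dots,b^l,a^l$. Write $R=\tilde R\prod_i(z-a^i)/(z-b^i)$. Then
\[
|\tilde R(b)|\,|a^1-b|\le\mu(b)<|a^1-b| ,
\]
so $|R_*(b_*)|\le1$. The limit edge has positive length, and $R_*$ is strictly monotone on it and vanishes at its other endpoint. Hence $|R_*|<1$ in its interior. By~\eqref{bounds} and dominated convergence, the component of $\Psi_\theta$ has a negative limit. This is a contradiction.
\end{proof}

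We now drop the symmetry. Consider marked triples $(\Sigma,o,x)$, where $\Sigma$ has genus $\gamma$, $o\in\Sigma$, and $x$ is the $2$-jet of a coordinate centered at $o$. They form a bundle over the Teichm\"uller space of pointed surfaces. Its total space has real dimension $6\gamma$ and tangent spaces $H^1(\Sigma,T\Sigma(-3o))$. Fix a spin structure, transported by the marking, and let $\mathcal X$ be the open subset on which $S$ has no nonzero holomorphic section. There every polar part belongs to a unique spinor. Define
\[
\sigma_1=(x^{-2}+O(1))\sqrt{dx},\qquad\sigma_2=(x^{-1}+O(x))\sqrt{dx},
\]
with no other poles; the constant term of $\sigma_2$ vanishes by the residue theorem. Up to a common sign, these spinors depend only on the $2$-jet of $x$. The form $\Phi$ of $(\sigma_1,\sigma_2)$ has no residue, and the \emph{period map} is
\[
\Pi:\mathcal X\to H^1(\Sigma,\R^3)\cong\R^{6\gamma},\qquad\Pi=[\Re\Phi].
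\]

A point of $\mathcal Z$ determines the curve $y^2=R(z)$, the point $o$ over $\infty$, the coordinate $x=z^{-1/2}$ with $xy\to1$, and the spinors
\[
\sigma_1^2=-\tfrac12y\,dz,\qquad\sigma_1\sigma_2=-\tfrac12dz,\qquad\sigma_2^2=-\tfrac12y^{-1}dz .
\]
They have no common zero. Their spin bundle has no nonzero holomorphic section, because a function with at most simple poles at the $\gamma$ Weierstrass points $b_i$ is constant. We choose this spin structure and obtain an injective map $\mathcal Z\to\mathcal X$.

The involutions $\tau_\pm(z,y)=(\overline z,\pm\overline y)$ generate a group $G$ of order $4$. It acts on $\mathcal X$ by changing the marking, conjugating the complex structure and replacing $x$ by $\pm\overline x$. This action fixes $\mathcal Z$ pointwise. The map $\Pi$ is equivariant if $\tau_+$ and $\tau_-$ act on $\R^3$ by reversing $x_2$ and $x_1$, respectively.

\begin{lemma}\label{kernel}
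At a zero of $\Pi$ in $\mathcal Z$, every vector in $\ker d\Pi$ is fixed by $G$.
\end{lemma}
\begin{proof}
It suffices to show that a vector in the kernel vanishes if it is reversed by $\tau_+$ or $\tau_-$. We treat $\tau_+$; for $\tau_-$, replace $\nu_2$ by $\nu_1$. Represent the vector by an anti-invariant variation $\dot J$ of the complex structure that vanishes near $o$, with $x$ fixed. The variation of $\Re\Phi$ is exact, say $d\dot f$, and we choose $\dot f$ anti-equivariant. Then $v=\dot f\cdot\nu$ is odd under $\tau_+$ and satisfies the Jacobi equation $\Delta v+|\nabla\nu|^2v=0$ off $o$.

Near $o$ we have $\dot\sigma_1=O(1)$ and $\dot\sigma_2=O(x)$, and $\dot\Phi$ has no residue. Hence $\dot f_1,\dot f_2=O(x^{-1})$ and $\dot f_3=O(1)$. Since $\nu_1,\nu_2=O(x)$, the function $v$ is bounded and extends smoothly across $o$.

By~\eqref{partial}, $R$ is real only on the real axis. Since $g=1/y$, the fixed set of $\tau_+$ is therefore $\{\nu_2=0\}$. The set $\{\nu_2>0\}$ is connected, as it consists of two half-planes glued along $\{R<0\}$. On this set, $v$ and $\nu_2$ solve the same Dirichlet problem, and the positive solution $\nu_2$ spans the first eigenspace. Thus $v$ is a multiple of $\nu_2$. After subtracting a constant from $\dot f$, we have $\dot f=df(Y)$ for a vector field $Y$. It follows that $\dot J$ is the Lie derivative of $J$ along $Y$. Near $o$, the field $Y$ is holomorphic and $O(x^3)$, because $|df|\asymp|x|^{-4}$. Hence $\dot J$ represents zero in $H^1(\Sigma,T\Sigma(-3o))$.
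\end{proof}

\begin{proposition}\label{stable}
There is a relatively compact open set $\Omega\subset\mathcal X$ such that $\sigma_1,\sigma_2$ have no common zero at any point of $\overline\Omega$, and every continuous map on $\overline\Omega$ sufficiently close to $\Pi$ has a zero.
\end{proposition}
\begin{proof}
The cycles over the edges form a basis of $H_1(\Sigma)$. A class in $H^1(\Sigma,\R^3)$ is fixed by $G$ exactly when its periods lie on the $x_1$-axis for edges with $R>0$ and on the $x_2$-axis for edges with $R<0$. Thus the fixed subspace $\mathcal W$ has dimension $2\gamma$, and the components of $\Pi|_{\mathcal Z}:\mathcal Z\to\mathcal W$ are those of $\Psi_{1/2}$ up to sign.

The quadratic differentials with at most a triple pole at $o$ that are fixed by $\tau_+\tau_-$ are $A(z)\,dz^2/(PT)$ with $\deg A<2\gamma$. By duality, the fixed part of the tangent space of $\mathcal X$ has real dimension $2\gamma$. At a zero of $\Pi|_{\mathcal Z}$, Lemma~\ref{kernel} shows that $d\Pi$ maps its invariant complement isomorphically onto the invariant complement of $\mathcal W$. Near the compact zero set of $\Pi|_{\mathcal Z}$, the map $\Pi$ is therefore transverse to $\mathcal W$. There $\Pi^{-1}(\mathcal W)$ is a manifold of dimension $2\gamma$, and $\mathcal Z$ is open in it by invariance of domain.

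Choose a small neighborhood $\Omega$ of this zero set with $\overline\Omega\cap\Pi^{-1}(\mathcal W)\subset\mathcal Z$. Then $\Pi\ne0$ on $\partial\Omega$. A small regular value of $\Pi|_{\mathcal Z}$ is a regular value of $\Pi|_\Omega$, and it has an odd number of preimages by Lemma~\ref{degree}. Thus $\Pi$ has odd degree on $\Omega$, which proves the assertion.
\end{proof}

For $\gamma=0$, we let $\Omega$ consist of the single triple $(\CP,0,x)$, which gives the Enneper surface.

\subsection{Orientable surfaces with an even number of ends}
Over $\overline\Omega$, choose a continuous family of coordinates $x$ with the given $2$-jets, defined on a disk of fixed radius. In this disk, the Szeg\H{o} kernel of $S$~\cite{Fay} has the form
\[
\Bigl(\frac1{x-x'}+k(x,x')\Bigr)\sqrt{dx}\sqrt{dx'},
\]
where $k$ is holomorphic, skew-symmetric and continuous on $\overline\Omega$. Put $x=\eps z$. For a function $u$ holomorphic on $|z|\ge L$ and vanishing at $\infty$, set
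\[
K_\eps u(z)=\frac{\eps}{2\pi\ii}\oint_{|z'|=L}k(\eps z,\eps z')\,u(z')\,dz' .
\]
Then $K_\eps u$ is holomorphic and $O(\eps)$ on the whole coordinate disk, and $(u+K_\eps u)\sqrt{dx}$ extends holomorphically to $\Sigma\setminus\{|z|<L\}$. Given two such functions with
\begin{equation}\label{normal}
\psi^-=z^{-2}+O(z^{-3}),\qquad\eta^-=z^{-1}+O(z^{-2}),
\end{equation}
we define
\begin{equation}\label{glued}
\psi=\psi^-+K_\eps\psi^-,\quad\eta=\eta^-+K_\eps\eta^-,\qquad
s_1=\eps^{-2}\psi\sqrt{dx},\quad s_2=\eps^{-1}\eta\sqrt{dx}.
\end{equation}
The Gauss map is $\eps\eta/\psi$, so $\eps$ also plays the role of a L\'opez--Ros parameter.

\begin{lemma}\label{outer}
Suppose that $\eps>0$, $\psi^-$ and $\eta^-$ depend continuously on the point of $\overline\Omega$, that~\eqref{normal} holds, and that $\psi^-,\eta^-$ have a fixed bound on $|z|\ge L$. There is a constant $L'$ such that, if $\max\eps$ is small enough, $s_1,s_2$ have no common zero outside $\{|z|<L'\}$. Moreover, $\Re\Phi$ is exact outside $\{|z|<L\}$ at some point of $\overline\Omega$.
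\end{lemma}
\begin{proof}
On every circle $|x|=\delta$, the functions $\eps^{-2}\psi^-$ and $\eps^{-1}\eta^-$ tend to $x^{-2}$ and $x^{-1}$. Hence $s_a\to\sigma_a$ on compact subsets of $\Sigma\setminus\{o\}$, uniformly over $\overline\Omega$. The periods tend to $\Pi$, so Proposition~\ref{stable} applies. Furthermore, $xs_2/\sqrt{dx}=1+O(z^{-1})+O(x)$. This excludes common zeros in $L'\eps\le|x|\le\delta$ for suitable fixed $L',\delta$, and the convergence excludes them outside $\{|x|<\delta\}$.
\end{proof}

\begin{proposition}\label{even}
If $M$ is orientable, then $\E(M)$ contains every even $n\ge4$.
\end{proposition}
\begin{proof}
Take a nondegenerate sphere from Example~\ref{bryant}, in a coordinate for which $\infty$ is neither an end nor a branch point of the Gauss map. The coefficients of $z^{-1}$ and $z^{-2}$ at $\infty$ are then coordinates on $\K(Z)$. For $u=\sum r_j/(z-z_j)$, the constant terms of $u+K_\eps u$ are given by the matrix in~\eqref{cj} plus the skew-symmetric matrix $(\eps k(\eps z_j,\eps z_i))$. By Lemma~\ref{rank} and the implicit function theorem, we can move the $z_j$ by $O(\eps)$, continuously over $\overline\Omega$, so that the Pfaffian of the sum vanishes. Its kernel is then two-dimensional and has a continuous basis $\psi^-,\eta^-$ satisfying~\eqref{normal} and converging to a basis of $\K(Z)$. For small $\eps$, the spinors~\eqref{glued} thus have $n$ embedded planar ends and no common zero in $|z|\le L'$. Lemma~\ref{outer} completes the proof.
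\end{proof}

\subsection{Exchanging a planar end for a cross-cap}
We now let the sphere have one additional planar end, of multiplicity $2m-1$, at $z=0$.

\begin{definition}\label{admissible}
Let $Z=\{z_1,\dots,z_n\}\subset\C^*$. A pair of spinors $\psi_0,\eta_0$ on $\CP$ without common zeros is \emph{admissible with $n$ ends} if, for some $m\ge1$:
\begin{enumerate}
\item[(i)] it has embedded planar ends at $Z$ and no poles outside $Z\cup\{0\}$;
\item[(ii)] $\psi_0$ and $\eta_0$ have orders $m$ and $-m$ at $0$;
\item[(iii)] $\psi_0=z^{-2}+O(z^{-3})$ and $\eta_0=z^{-1}+O(z^{-2})$ at $\infty$;
\item[(iv)] the only elements of $\K(Z)$ vanishing to order $m$ at $0$ are the multiples of $\psi_0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{crosscap}
If there is an admissible pair with $n$ ends, then $n\in\E(M)$ for every closed surface $M$ of odd Euler characteristic.
\end{proposition}
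\begin{proof}
Let $\chi(M)=1-2\gamma$, and number the ends so that $\psi_0$ has a pole at $z_n$. We obtain $M$ by removing a small disk $|z|<\rho$ from $\Sigma$ and identifying boundary points by $I(z)=-\rho^2/\overline z$. Put
\[
u^\dagger(z)=\frac\rho z\,\overline{u(I(z))},\qquad\text{so that}\quad u^{\dagger\dagger}=-u .
\]
By~\eqref{weier} and~\eqref{glued}, the identity $\eps\eta=\ii\psi^\dagger$ implies $I^*\Phi=\overline\Phi$. This identity holds near the circle if
\begin{equation}\label{ansatz}
\psi=z^mU-\ii\eps(B+V)^\dagger,\qquad\eta=B+V+\frac\ii\eps(z^mU)^\dagger .
\end{equation}
Here $B=\sum_{l=1}^m\beta_lz^{-l}$, and $U,V$ belong to the Banach space of bounded holomorphic functions on a fixed disk $\mathbb D$ about $0$ whose closure avoids $Z$. We put $\eps=\kappa\rho^{2m}$ and
\[
\psi^-=\sum_j\frac{r_j}{z-z_j}-\ii\eps V^\dagger,\qquad
\eta^-=\sum_j\frac{q_j}{z-z_j}+B+\frac\ii\eps(z^mU)^\dagger .
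\]
The unknowns are $z_j,r_j,q_j,B,U,V$ and $\kappa>0$.

\emph{The equations.} The functions $\psi,\eta$ of~\eqref{glued} have the form~\eqref{ansatz} if
\begin{equation}\label{match}
\sum_j\frac{r_j}{z-z_j}+K_\eps\psi^-=z^mU-\ii\eps B^\dagger,\qquad
\sum_j\frac{q_j}{z-z_j}+K_\eps\eta^-=V\qquad\text{on }\mathbb D .
\end{equation}
We also impose~\eqref{normal} and
\begin{equation}\label{consts}
c_j(\psi)=c_j(\eta)=0\qquad(j<n).
\end{equation}
The last equation is $\oint_{|z|=\rho}\psi\eta\,dz=0$. If $\alpha_l$ are the Laurent coefficients of the expression for $\psi$ in~\eqref{ansatz}, it reads $\sum_l(-1)^l\rho^{2l}|\alpha_l|^2=0$. The leading terms have $l=m$ and $l=m-1$. Dividing by $(-1)^m\rho^{2m}$ gives the real equation
\begin{equation}\label{balance}
|U(0)|^2-\kappa^2|\beta_m|^2+O(\rho^2)=0 .
\end{equation}

The polynomial $\eps B^\dagger$ is $O(\rho)$, and so are $\eps V^\dagger$ and $\eps^{-1}(z^mU)^\dagger$ outside $\mathbb D$. Hence the system \eqref{normal}, \eqref{match}--\eqref{balance} converges in $C^1$ as $\rho\to0$, uniformly over $\overline\Omega$. In the limit, \eqref{match} says that $\psi=\sum r_j/(z-z_j)$ vanishes to order $m$ at $0$, and it determines $U,V$. The limit system is solved by $\psi_0,\eta_0$ and $\kappa=|U(0)/\beta_m|$.

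Its linearization is triangular and surjective. Indeed, Lemma~\ref{indep}(a) with $m'=1$, together with scaling $\psi$, treats the equations for $\psi$. Lemma~\ref{indep}(b), together with scaling $\eta$, treats those for $\eta$. Finally, $\kappa$ treats~\eqref{balance}. The kernel is finite-dimensional. On a complement of it, the implicit function theorem gives solutions for small $\rho$. They are continuous on $\overline\Omega$ and converge uniformly to the limit solution.

\emph{The last end.} Since $I$ preserves the oriented circle $|z|=\rho$, the period of $\Phi$ on it is real. Its third component vanishes by~\eqref{balance}. The residue theorem and~\eqref{consts} show that the residue of $\Phi$ at $z_n$ is purely imaginary and horizontal. It is therefore a horizontal multiple of the limiting normal. This normal is nearly vertical, because $g(z_n)=\eps q_n/r_n$. Thus the residue vanishes. All $n$ ends are embedded and planar, and the period on the circle is zero.

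\emph{Regularity.} For $\rho\le|z|\le\delta$, equation~\eqref{ansatz} gives, with $\alpha=U(0)$,
\begin{equation}\label{moebius}
z^{-m}\psi=\alpha-\ii(-1)^m\kappa\overline{\beta_m}\,\frac\rho z+O(\delta),\qquad
z^m\eta=\beta_m+\ii(-1)^m\frac{\overline\alpha}\kappa\,\frac\rho z+O(\delta).
\end{equation}
By~\eqref{balance}, $z^{-m}\psi/\alpha+z^m\eta/\beta_m=2+O(\delta)$. So there is no common zero in this annulus for a small fixed $\delta$. On $\delta\le|z|\le L'$, common zeros are excluded by convergence to $\psi_0,\eta_0$.

Lemma~\ref{outer} now gives a point of $\overline\Omega$ at which $f=\Re\int\Phi$ is a single-valued immersion. Near the circle, $f\circ I-f$ is constant, and this constant vanishes because $I^2$ is the identity. Hence $f$ descends to $M$ with $n$ points removed.
\end{proof}

\begin{remark}[Comparison with earlier examples]
The leading terms in~\eqref{moebius} are the spinors of a complete minimal M\"obius strip, that of Meeks~\cite{Me} for $m=1$ and that of Oliveira~\cite{Ol} for $m=2$. Kusner and Schmitt~\cite{KS} observed that three-ended projective planes degenerate to a M\"obius strip, and Proposition~\ref{crosscap} reverses such a degeneration. We use only $m=1,2$. The exchanged end then has multiplicity $1$ or $3$ and Gauss map of branch order $2$ or $4$, as do the planar ends in~\cite{TY}.
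\end{remark}

\section{Catenoidal necks at points of tangency}\label{sec:necks}
In this section, we join tangent sheets by several small necks while keeping every end planar. When one of the sheets is a plane, we use two points of tangency with opposite total fluxes, so that the plane acquires no logarithmic growth.

\begin{proposition}\label{necks}
Let $f$ be a nondegenerate surface with $n$ embedded planar ends on $M_0=S^2$ or $\RP$, and let $\gamma\ge1$.
\begin{enumerate}
\item[(a)] Suppose that a plane is tangent to $f$ at two nonumbilic points with different images. Then $n+1\in\E(M)$ for a surface $M$ with $\chi(M)=\chi(M_0)-2\gamma$. It is orientable exactly when $M_0=S^2$ and the normals at the two points agree.
\item[(b)] Let $M_0=S^2$. Suppose that $f(p)=f(q)$ and $\nu(p)=\nu(q)$, that the second fundamental forms at $p$ and $q$ differ, and that $\nu(p)\cdot\int_q^p\Phi\ne0$. Then $n\in\E(M)$ for the nonorientable surface $M$ with $\chi(M)=2-2\gamma$.
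\end{enumerate}
\end{proposition}

We treat both cases on an orientation cover. In (a), add the plane to $M_0$ as a second component. Let $\Sigma$ be the orientation cover of the result, with involution $I$. It is a disjoint union of spheres, two for each orientable component. Each tangency lifts to a \emph{contact pair} in $\Sigma$, again denoted by $(p,q)$, with $f(p)=f(q)$ and opposite normals. In (a), we choose both points $q$ on the same sphere over the plane.

By Lemma~\ref{span}, $M_0$ has three ends with independent normals. We call these ends, the end of the plane in (a), and their lifts \emph{free}. Let $\mathcal U$ be the manifold of $I$-invariant harmonic maps $f_u$ near $f$ for which $\Phi_u=2\partial f_u$ has one double pole near each end, with zero residue unless the end is free. All residues are real. Conformality is not required.

Fix local coordinates at the ends that are compatible with $I$, and translate them to the poles of $\Phi_u$. The polar part of $\Phi_u\cdot\Phi_u$ lies in the space $\mathcal T$ of polar parts of order at most $4$ that have no term of order $3$ at the nonfree ends. Taking residues against the holomorphic vector fields on $\Sigma$ defines a surjective linear map $\ell_u$ on $\mathcal T$. For $f_u=f$, its kernel $\mathcal T_0$ consists of the polar parts in $\mathcal T$ of meromorphic quadratic differentials. Choose an $I$-equivariant projection $\pi:\mathcal T\to\mathcal T_0$, and put
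\[
\mathcal Q(\Phi_u)=\pi(\text{polar part of }\Phi_u\cdot\Phi_u),\qquad
\delta(u)=N\cdot\bigl(f_u(p)-f_u(q)\bigr).
\]
Here $N$ is a fixed unit normal of the common tangent plane. The map $\mathcal Q$ takes values in the invariant part of $\mathcal T_0$, and $\delta$ has one component for each contact pair.

\begin{lemma}\label{submersion}
The map $(\mathcal Q,\delta)$ is a submersion at $f$.
\end{lemma}
\begin{proof}
Rigid motions of the plane in (a), and the associated family in (b), preserve $\mathcal Q=0$ and give arbitrary first variations of $\delta$. It remains to consider $\mathcal Q$. By averaging, we may ignore $I$ and treat each sphere separately. On the plane, $\Phi=v\,dz$ and the only condition is $v\cdot v=0$, so the assertion is clear.

On a nonflat sphere with $n'$ ends, the numerators $P_1,P_2$ of the spinors are coprime binary forms of degree $n'-1$. The ideal $(P_1,P_2)$ contains all forms of degree at least $2n'-3$, so its square contains all forms of degree $4n'-4$. Hence any quadratic differential with polar part in $\mathcal T_0$ equals $2\Phi\cdot\dot\Phi$, where $\dot\Phi$ has at most double poles at the ends.

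We must correct the residues of $\dot\Phi$. Let $v_j$ be the leading coefficient of $\Phi$ at the $j$th end. Varying the poles and residues of the spinors does not change $\Phi\cdot\dot\Phi$. It changes the $j$th residue by an element of $v_j^\perp$ that depends injectively on the variations of the two constant terms. By Lemma~\ref{rank}, these changes fill the $(2n'-3)$-dimensional space of tuples in $\bigoplus v_j^\perp$ with sum zero. So it suffices to find real vectors $y_j$, zero at the nonfree ends, with
\[
v_j\cdot y_j=v_j\cdot\Res_j\dot\Phi,\qquad\textstyle\sum y_j=0 .
\]
The first condition holds at the nonfree ends by the definition of $\mathcal T$. At the free ends it fixes the tangential part of $y_j$, and the normal parts can be chosen to satisfy the second condition.
\end{proof}

We restrict $u$ to a submanifold on which $(\mathcal Q,\delta)$ are coordinates.

\begin{proof}[Proof of Proposition~\ref{necks}]
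We insert $k=\gamma$ necks at the first contact pair and, in (a), $k=1$ neck at the second. We suppress the index of the pair. Take an orthonormal frame with third vector $N$ and M\"obius coordinates $\zeta,\zeta'$ centered at $p,q$ such that
\[
\Phi=\bigl((1,-\ii,0)+O(\zeta)\bigr)d\zeta,\qquad\Phi=\bigl((1,\ii,0)+O(\zeta')\bigr)d\zeta' .
\]
Let the third components begin with $\lambda\zeta\,d\zeta$ and $\lambda'\zeta'd\zeta'$. The second fundamental forms differ, which means that $\lambda\ne\overline{\lambda'}$.

\emph{The forms.} For $i=1,\dots,k$, take parameters $\xi_i,\xi_i',\tau_i,h_i\in\C$ and $\kappa_i\in\R$, and put
\[
x_i=\zeta-\eps\xi_i,\quad y_i=\zeta'-\eps\xi_i',\quad t_i=\eps^4\tau_i,\quad
\mathbf c_i=(\eps^3\Re h_i,\ \eps^3\Im h_i,\ \eps^2\kappa_i).
\]
Determine $u$ by $(\mathcal Q,\delta)=\eps^2|\log\eps|\,(w,d)$, where $w,d$ are further parameters. All parameters range over a compact set on which the $\xi_i$ are distinct, the $\xi'_i$ are distinct, and $\tau_i\kappa_i\ne0$. Remove the disks $|x_i|,|y_i|<|t_i|^{1/2}$, glue by $x_iy_i=t_i$, and do the same at their images under $I$. We obtain a Riemann surface $\Sigma_\eps$ on which $I$ acts freely. The quotient $M$ has the topology stated in the proposition.

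Let $a$ run through the centers of the removed disks. Denote its coordinate by $x$, and the center to which it is glued by $a'$. Put $\mathbf c_a=\mathbf c_i$ at $x_i=0$ and $\mathbf c_a=-\mathbf c_i$ at $y_i=0$, with $\mathbf c_{I(a)}=\mathbf c_a$. Let $\omega_a$ be the form with simple poles of residue $1$ at $a$ and $-1$ at a free end on the same sphere, chosen equivariantly. We seek
\[
\Phi_\eps=\Phi_u+\sum_a(\mathbf c_a\omega_a+\Theta_a),
\]
where $\Theta_a$ is a series in $x^{-l}dx$, $l\ge2$, on the sphere containing $a$. This form descends to $\Sigma_\eps$ exactly when each $\Theta_a$ is the pullback, by the gluing map, of the regular part of $\Phi_\eps$ at $a'$.

Fix $r>0$ so that the disks $|x|<r\eps$ are disjoint. The pullback of a bounded form on one of them is $O(\eps^2)$ on the others. The condition is therefore a contracting affine system for the regular parts on these disks. Its unique solution is continuous in the parameters and satisfies $I^*\Phi_\eps=\overline{\Phi_\eps}$. On the $i$th neck,
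\begin{equation}\label{neckform}
\Phi_\eps=\Bigl(A(x_i)+\frac{\mathbf c_i}{x_i}-\frac{t_i}{x_i^2}B(y_i)\Bigr)dx_i ,
\end{equation}
where, on the disks of radius $r\eps$,
\begin{equation}\label{regular}
A=\frac{\Phi_u}{d\zeta}+\sum_{j\ne i}\frac{\mathbf c_j}{x_j}+O(\eps^2),\qquad
B=\frac{\Phi_u}{d\zeta'}-\sum_{j\ne i}\frac{\mathbf c_j}{y_j}+O(\eps^2).
\end{equation}

\emph{The equations.} Let $Q=\Phi_\eps\cdot\Phi_\eps$. By~\eqref{neckform}, \eqref{regular} and Cauchy's estimates, the coefficients of $x_i^{-2}dx_i^2$, $x_i^{-1}dx_i^2$ and $y_i^{-1}dy_i^2$ in $Q$ are
\begin{equation}\label{coeffs}
\mathbf c_i\cdot\mathbf c_i-4t_i+O(\eps^5),\qquad
2\mathbf c_i\cdot A(0)+O(\eps^4),\qquad
-2\mathbf c_i\cdot B(0)+O(\eps^4).
\end{equation}
Integrating term by term gives an $I$-invariant primitive $f_\eps$ of $\Re\Phi_\eps$ on $\Sigma$ minus the disks. Here we start from $f_u$, normalize $\Re\int\omega_a=\log|x|+o(1)$ at $a$, and let $\int\Theta_a$ vanish at $x=\infty$. The jump of $f_\eps$ across the $i$th neck is constant. Evaluating it at $|x_i|=|y_i|$ gives
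\begin{equation}\label{jump}
f_u|_{x_i=0}-f_u|_{y_i=0}+2\log\eps\Bigl(\mathbf c_i+\sum_j\mathbf c_j\Bigr)+O(\eps^2).
\end{equation}
Finally, $\mathcal Q(\Phi_\eps)=\mathcal Q(\Phi_u)+O(\eps^2)$.

We require~\eqref{coeffs}, \eqref{jump} and $\mathcal Q(\Phi_\eps)$ to vanish. We also require $\sum\kappa_i=1$ at the first contact pair and $\sum\kappa_i=-1$ at the second. Divide the expressions in~\eqref{coeffs} by $\eps^4$ and $\pm2\eps^3$, and the tangential part of~\eqref{jump} by $\eps$. Divide its normal part and $\mathcal Q(\Phi_\eps)$ by $\eps^2|\log\eps|$. As $\eps\to0$, the equations converge uniformly to
\begin{gather*}
\kappa_i^2=4\tau_i,\qquad\xi_i=\overline{\xi_i'},\qquad d=2\kappa_i+2\sum_j\kappa_j,\qquad\sum_j\kappa_j=\pm1,\qquad w=0,\\
\kappa_i\Bigl(\lambda\xi_i+\sum_{j\ne i}\frac{\kappa_j}{\xi_i-\xi_j}\Bigr)+\overline{h_i}=0,\qquad
\kappa_i\Bigl(\lambda'\xi'_i-\sum_{j\ne i}\frac{\kappa_j}{\xi'_i-\xi'_j}\Bigr)+h_i=0 .
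\end{gather*}
The first line gives $\kappa_i=\kappa:=\pm1/k$ and determines $d,\tau_i,\xi'_i,w$. Eliminating $h_i$ from the second leaves
\[
(\lambda-\overline{\lambda'})\,\xi_i+2\kappa\sum_{j\ne i}\frac1{\xi_i-\xi_j}=0 .
\]
The zeros $\vartheta_i$ of the $k$th Hermite polynomial satisfy $\sum_{j\ne i}(\vartheta_i-\vartheta_j)^{-1}=\vartheta_i$. Hence $\xi_i=b\vartheta_i$ is a solution if $b^2=-2\kappa/(\lambda-\overline{\lambda'})$. The linearization is $\lambda-\overline{\lambda'}$ times the positive definite map
\[
(\dot\xi_i)\longmapsto\Bigl(\dot\xi_i+\sum_{j\ne i}\frac{\dot\xi_i-\dot\xi_j}{(\vartheta_i-\vartheta_j)^2}\Bigr).
\]
The limit system thus has a nondegenerate zero. By the Brouwer degree, the exact system has a solution for all small $\eps$, and then $f_\eps$ descends to $M$ minus the ends.

\emph{Conformality.} The gluing map takes $y_i^{-1}dy_i^2$ to a multiple of $x_i^{-3}dx_i^2$. Thus $Q$ has no terms of order $-1,-2,-3$ at any center. By the residue theorem, its polar part at the ends lies in $\ker\ell_u$. Since $\pi$ is injective on this kernel for small $\eps$, the polar part vanishes. Hence $Q$ is the sum of its singular parts at the centers. Each of them is the pullback of the regular part of $Q$ at the opposite center. This is a homogeneous contracting system, now with factor $O(\eps^4)$, so $Q=0$.

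\emph{Regularity.} Outside the disks $|x|\le L\eps^2$ and away from the ends, $\Phi_\eps-\Phi=O(1/L)+o(1)$. The ends remain double poles. For a large fixed $L$, there is therefore no zero outside these disks. Inside them, the third component of $\Phi_\eps/dx$ is $\pm\eps^2\kappa_i/x+O(\eps)$ by~\eqref{neckform}, and this does not vanish.

\emph{Planar ends.} Only the free ends can have residues, and each residue is a real multiple of the limiting normal. At the end of the plane, the residue is the sum of all $\mathbf c_i$ from both contact pairs. Its $N$-component is zero, while the normal is close to $N$, so it vanishes. Ends interchanged by $I$ have equal residues. The residue theorem on $\Sigma_\eps$ now shows that the residues at the three free ends of $M_0$ add up to zero. Their normals are independent, so these residues vanish as well.
\end{proof}

\section{Examples and classification}\label{sec:examples}
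We now obtain the data required by Propositions~\ref{crosscap} and~\ref{necks} from the spinors~\eqref{basic}. We begin with the admissible pairs.

\begin{example}[Admissible pairs]\label{pairs}
Let $n=3$ or $n\ge5$, and let $p=2e+1$ be the largest odd integer not exceeding $n$. We start from $\psi_*$ and
\[
(m,\eta_*,Z)=\begin{cases}(1,\ \eta_{(1)},\ Z_p),&n\text{ odd},\\
(2,\ \eta_{(0)}+\eta_{(2)},\ Z_p\cup\{\infty\}),&n\text{ even}.\end{cases}
\]
In both cases $e\ge m$, so $\eta_*$ has a pole of order exactly $m$ at $0$. The pair has embedded planar ends at $Z$ and no common zero. Condition~(iv) of Definition~\ref{admissible} holds by Example~\ref{bryant}, since $\eta_{(0)}(0)\ne0$.

By Lemma~\ref{indep}(a), we can move the $p$ poles and residues of $\psi_*$ while keeping $c_1=\dots=c_{p-1}=0$, and prescribe small values for its first $e$ coefficients at $0$ and at $\infty$. This remains possible after adding a small constant $t$ to the function. We choose a deformation $\psi_0$ of order exactly $m$ at $0$ such that, at $\infty$,
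\[
\psi_0=cz^{-2}+O(z^{-3})\quad(n\text{ odd}),\qquad
\psi_0=t+cz^{-e-1}+O(z^{-e-2})\quad(n\text{ even}),
\]
with $c,t\ne0$. The residue theorem for $\psi_0^2\,dz$ gives $c_p(\psi_0)=0$.

Condition~(iv) persists by semicontinuity. Lemma~\ref{indep}(b), which is invariant under M\"obius changes of coordinate fixing $0$, gives a deformation $\eta_0$ of $\eta_*$ with no constant terms on the new set $Z$. For a small deformation, all poles persist and no common zero appears. If $n$ is odd, $\psi_0$ has a simple zero at $\infty$. If $n$ is even, it has $e+1$ simple zeros near $\infty$, and we move one of them to $\infty$ by a M\"obius transformation fixing $0$. After multiplication by constants, $\psi_0,\eta_0$ are admissible with $n$ ends.
\end{example}

The points of tangency for Proposition~\ref{necks} come from local computations.

\begin{example}[Bitangent planes with equal normals]\label{equal}
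Let $f$ be a nondegenerate sphere or projective plane. The quadratic differential $\Wr(s_1,s_2)\,dz^2$ on $\CP$ is nonzero, so it has a pole at some end. After a rotation, we can choose a coordinate there with
\begin{equation}\label{endform}
g=x^2,\qquad s_1=\bigl(r/x+O(x)\bigr)\sqrt{dx},\quad r\ne0 .
\end{equation}
For small $x\ne0$, the points $\pm x$ are nonumbilic and have the same normal and different images. The function $\nu(x)\cdot(f(x)-f(-x))$ is odd, so it vanishes somewhere on every small circle. This gives a plane as in Proposition~\ref{necks}(a), with equal normals.
\end{example}

For a sphere, we may also change the basis of $\K(Z)$. The resulting Goursat transform is again nondegenerate, with the same ends and umbilics.

\begin{example}[Bitangent planes with opposite normals]\label{opposite}
On a nondegenerate sphere, take a nonumbilic point $q$ and a nonzero $s_1\in\K(Z)$ vanishing at $q$. For $p\ne q$ close to $q$, we have $\int_q^ps_1^2\ne0$, and we can complete $s_1$ to a basis with $s_2(p)=0$. The normals at $p,q$ are then vertical and opposite. Multiply $s_2$ by a small constant so that
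\[
\Re\int_q^ps_1s_2=0,\qquad\Bigl|\int_q^ps_2^2\Bigr|<\Bigl|\int_q^ps_1^2\Bigr| .
\]
By~\eqref{weier}, $f(p)$ and $f(q)$ are different points of the same horizontal plane.
\end{example}

\begin{example}[Self-tangencies]\label{self}
On a nondegenerate sphere, let $p,q$ be the points $\pm x_0$ near the end~\eqref{endform}. Replace $s_2$ by $s_2-x_0^2s_1$, which vanishes at both points, and put $F_{ab}=\int_q^ps_as_b$. As $x_0\to0$,
\[
F_{22}\sim-\tfrac{16}3r^2x_0^3,\qquad\det F\sim-\tfrac{16}3r^4x_0^2,\qquad
\frac{s_2'}{s_1^3}(\pm x_0)\sim\pm\frac{2x_0^3}{r^2}.
\]
Fix a small $x_0$. The substitutions $(s_1,s_2)\mapsto(as_1+bs_2,cs_2)$ act transitively on symmetric matrices with $F_{22}\ne0$ and $\det F\ne0$. We may therefore arrange that $F_{11}=F_{22}=1$ and $F_{12}=\ii$, that is, $\int_q^p\Phi=(0,\ii,\ii)$. Then $f(p)=f(q)$, and the two normals are equal and vertical. The second fundamental forms are represented by the values of $s_2'/s_1^3$. Both values have been multiplied by $c/a^3$, so they still differ. Thus Proposition~\ref{necks}(b) applies.
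\end{example}

We can now prove the classification.

\begin{theorem}\label{main}
Let $M$ be a closed connected surface other than the sphere, and let $n\ge1$. Then $M$ with $n$ points removed admits a complete minimal immersion into $\R^3$ with finite total curvature and embedded planar ends if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $\chi(M)$ is even and $n\ge4$;
\item[(ii)] $\chi(M)$ is odd, $n\ge3$, and $(M,n)\ne(\RP,4)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions are necessary by Propositions~\ref{three} and~\ref{four}. For the converse, recall that Example~\ref{bryant} gives nondegenerate spheres with every even number of ends from four on.
\begin{itemize}
\item \textit{Orientable surfaces.} Proposition~\ref{even} gives all even $n\ge4$. Example~\ref{equal} and Proposition~\ref{necks}(a) give all odd $n\ge5$.
\item \textit{Nonorientable surfaces with even Euler characteristic.} Example~\ref{self} and Proposition~\ref{necks}(b) give all even $n\ge4$. Example~\ref{opposite} and Proposition~\ref{necks}(a) give all odd $n\ge5$.
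\item \textit{Odd Euler characteristic, $n\ne4$.} Example~\ref{pairs} and Proposition~\ref{crosscap} give $n=3$ and all $n\ge5$.
\item \textit{Odd Euler characteristic, $n=4$.} Take a three-ended projective plane, and let $Z$ be the six ends of its orientation cover. By skew-symmetry, $\dim\K(Z)$ is even. If it were at least $4$, a nonzero element would have at most three poles and vanish at the other three points of $Z$. This is impossible, because a spinor on $\CP$ has fewer zeros than poles. So the surface is nondegenerate. Example~\ref{equal} and Proposition~\ref{necks}(a) give $n=4$ whenever $\chi(M)=1-2\gamma$ with $\gamma\ge1$.\qedhere
\end{itemize}
\end{proof}

Inversion turns these examples into closed Willmore surfaces.

\begin{corollary}\label{willmore}
For every pair $(M,n)$ in Theorem~\ref{main}, there is a Willmore immersion of $M$ into $\R^3$ with $\int H^2dA=4\pi n$. In particular, every closed surface has a Willmore immersion of energy $16\pi$. If $\chi(M)$ is odd, the immersion with $n=3$ minimizes the Willmore energy among all immersions of $M$.
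\end{corollary}
\begin{proof}
The inversion of a surface with $n$ embedded planar ends, centered off the surface, extends to a Willmore immersion of energy $4\pi n$~\cite{Br84,Ku87}. For the value $16\pi$, the second assertion is to be read for the surfaces with $4\in\E(M)$, that is, for every $M\ne\RP$; the sphere is covered by Example~\ref{bryant}. If $\chi(M)$ is odd, a generic immersion has a triple point~\cite{Ba}. The Li--Yau inequality~\cite{LY} then bounds its energy below by $12\pi$, and this bound extends to all immersions by approximation, as in~\cite{Ku89}.
\end{proof}

\medskip
\noindent\textbf{Correction to Corollary~\ref{willmore}.} Its second sentence should read: ``In particular, every closed surface other than $\RP$ has a Willmore immersion of energy $16\pi$.'' This is what the proof establishes; the projective plane is excluded by Proposition~\ref{four}.

\end{document}
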